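\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,theorem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathcal{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Finite time singularities for the\\ semigeostrophic patch problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional periodic semigeostrophic equations with a density that takes two positive values. We show that this patch problem is locally well-posed for $C^{1,\gamma}$ interfaces and piecewise H\"older velocity gradients. We then prove that, for every size of the jump and all small $\gamma$, some of these solutions develop an infinite velocity gradient in finite time.
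\end{abstract}

\section{Introduction}

We study two air masses of constant potential vorticity in the semigeostrophic approximation, a model designed to describe the formation of atmospheric fronts \cite{Hos}. The flow is two-dimensional and periodic, with no walls and no forcing.

In dual variables \cite{BB,Loe} the unknown is the inverse potential vorticity $\rho(z,t)$, a function of mean one on $\T^2$, where $\T=\R/2\pi\mathbb Z$ and $z=(x,y)$. It satisfies
\begin{equation}\label{sg}
\begin{array}{ll}
\rho_t+U\cdot\nabla\rho=0&\qquad\text{(Transport)}\\
U=(\nabla\psi-z)^\perp&\qquad\text{(Geostrophic wind)}\\
\det D^2\psi=\rho&\qquad\text{(Monge--Amp\`ere equation)}
\end{array}
\end{equation}
where $\psi$ is convex, $\psi-|z|^2/2$ is periodic and $(v_1,v_2)^\perp=(-v_2,v_1)$. If the determinant is linearized at the identity, \eqref{sg} becomes the 2D Euler equation with vorticity $\rho-1$. The analogue of a vortex patch is
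\begin{equation}\label{patch}
\rho(z,t)=\left\{\begin{array}{ll}\rho_+&\text{in }\Omega^+(t),\\ \rho_-&\text{in }\Omega^-(t),\end{array}\right.\qquad 0<\rho_-<1<\rho_+ .
\end{equation}

Global weak solutions of \eqref{sg} were constructed by Benamou and Brenier \cite{BB}, and in the physical variables by Ambrosio, Colombo, De Philippis and Figalli \cite{ACDF}. Loeper \cite{Loe} proved local existence and uniqueness for positive H\"older densities. Whether regular solutions stay regular is a well-known open problem (see \cite{Loe,Fig}). The classical fronts of Hoskins and Bretherton \cite{HB} form at a rigid boundary. Wang \cite{Wang} showed that a density bounded above and below may have a potential with unbounded Hessian, but his examples involve no evolution. As far as we know, no regular solution of \eqref{sg} with such a density has been shown to break down. For the Euler equation, by contrast, $C^{1,\gamma}$ patches keep a Lipschitz velocity for all time and for every $\gamma>0$, by the theorems of Chemin \cite{Che} and of Bertozzi and Constantin \cite{BC}.

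We have two goals. The first is to show that the problem \eqref{sg}--\eqref{patch} is locally well-posed for $C^{1,\gamma}$ patches with piecewise $C^\gamma$ Hessian (Theorem \ref{lwp}). The second is to show that global regularity fails in this class (Theorem \ref{main}). For any $\rho_\pm$, however close to one, and all small $\gamma$, we construct a solution with
$$
\lim_{t\to T^*}\|\nabla U(t)\|_{L^\infty}=\infty,\qquad T^*<\infty .
$$
Its interfaces remain nearly flat graphs, bounded in $C^{1,\gamma}$, up to time $T^*$.

Our starting point is the argument by which C\'ordoba and Gancedo \cite{CG} bounded the velocity of the multi-phase Muskat problem (see also \cite{BC,MOV}). An even kernel has zero mean on half spheres, so a flat interface contributes nothing. Each scale contributes only the angle by which the interface departs from a plane, and these angles are summable on a $C^{1,\gamma}$ surface. We prove that this cancellation survives for the Monge--Amp\`ere equation, and we keep track of the sign of the sum. Let $g$ be the slope of the interface, $g_o$ its odd part, and $\mu$ the second derivative of $\psi$ along the interface. To first order,
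\begin{equation}\label{idea}
\mu(0)\approx 1+\big(\sqrt{\rho_+}-\sqrt{\rho_-}\,\big)\,\frac2\pi\int_0^1 g_o(r)\,\frac{dr}{r}.
\end{equation}
In the linear problems it is enough that this integral be finite. Here the transversal second derivative is about $\rho/\mu$, so the Hessian becomes infinite when the integral reaches a \emph{finite} value. We compute the second order correction to \eqref{idea} and show that the flow drives $\mu(0)$ to zero. The idea of taking a small H\"older exponent, so that a sum over scales dominates all local terms, is due to Elgindi and Jeong \cite{EJ} and Elgindi \cite{Elg}. A related leading term appears in the work of Kiselev and \v Sver\'ak \cite{KS}.

We stress that $\gamma$ has to be small, depending on $\rho_\pm$. We do not decide whether smooth densities, or patches with smooth boundary, can become singular.

Section 2 contains the equations satisfied on the interface, and Section 3 the local theory. In Section 4 we estimate the Hessian with constants that are uniform up to the singularity. The singular solutions are built in Section 5.

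\section{The equations on the interface}

A \emph{patch} is a density \eqref{patch} whose phases are separated by finitely many disjoint closed $C^{1,\gamma}$ curves. It is \emph{regular} if $\psi\in C^{1,1}$ and $D^2\psi$ is $C^\gamma$ up to the boundary in each phase. We write $\|D^2\psi\|_\gamma$ for the sum of the two H\"older norms. A \emph{regular solution} is a family of regular patches, transported by $U$, with $\|D^2\psi\|_\gamma$ locally bounded in time.

The potentials of two regular patches satisfy
\begin{equation}\label{diff}
\dv\big(\cof(D^2\psi_1+D^2\psi_2)\nabla(\psi_1-\psi_2)\big)=2(\rho_1-\rho_2).
\end{equation}
Since $\cof D^2\psi_1\geq0$, testing with $\psi_1-\psi_2$ gives
\begin{equation}\label{stab}
\|\nabla(\psi_1-\psi_2)\|_{L^2}\leq C(\psi_2)\|\rho_1-\rho_2\|_{H^{-1}}
\end{equation}
(compare \cite{Loe}). In particular a regular patch determines $\nabla\psi$.

Let $\Gamma$ be an interface which is a graph over $x$, with $\Omega^+$ above it. Parametrize it by $(x(s,t),y(s,t))$, where $s\in\T$ is a Lagrangian label, and let $(p,q)$ be the trace of $\nabla\psi$. We put
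$$
J=x_s,\qquad g=\frac{y_s}{J},\qquad m=\frac{p_s}{J},\qquad n=\frac{q_s}{J},\qquad \mu=m+ng .
$$
Thus $\mu>0$ is the second derivative of $\psi$ in the direction $(1,g)$. Periodicity gives
\begin{equation}\label{means}
\int_\T gJ\,ds=\int_\T nJ\,ds=0,\qquad \int_\T mJ\,ds=\int_\T J\,ds=2\pi .
\end{equation}
Differentiating $x_t=y-q$ and $y_t=p-x$ in $s$, we find
\begin{equation}\label{evol}
g_t=\mu-1-g^2,\qquad (\log J)_t=g-n .
\end{equation}

It remains to relate $\mu$ and $n$ to $g$. We use the holomorphic structure of the equation $\det D^2\psi=\text{const}$, which goes back to J\"orgens \cite{Jor}. Set
$$
a=a_+=\sqrt{\rho_+},\qquad b=a_-=\sqrt{\rho_-},\qquad \kappa=a-b,
$$
and in $\Omega^\pm$ define $\Phi_\pm=x+i\psi_y/a_\pm$ and $\zeta_\pm=\psi_x+ia_\pm y$. As $\psi_{yy}>0$, the function $\Phi_\pm$ is a coordinate that preserves the two sides of $\Gamma$. The Monge--Amp\`ere equation says that $d\zeta_\pm\wedge d\Phi_\pm=0$. Hence
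\begin{equation}\label{Zbulk}
Z_\pm=\frac{d\zeta_\pm}{d\Phi_\pm}=\frac{a_\pm^2-ia_\pm\psi_{xy}}{\psi_{yy}}
\end{equation}
is a periodic holomorphic function of $\Phi_\pm$ with positive real part, and it determines $D^2\psi$. On $\Gamma$ we have $Z_\pm=(m+ia_\pm g)/(1+in/a_\pm)$, that is,
\begin{equation}\label{Z}
R_\pm:=\re Z_\pm=\frac{\mu}{1+n^2/a_\pm^2},\qquad \im Z_\pm=a_\pm g-\frac{nR_\pm}{a_\pm}.
\end{equation}
In particular, the two traces of $\psi_{yy}$ on $\Gamma$ are
\begin{equation}\label{psiyy}
\psi_{yy}^\pm=\frac{\rho_\pm+n^2}{\mu}.
\end{equation}

\section{Well-posedness for regular patches}

We will use the Schauder estimate for transmission problems \cite{XB}. It states that if $B$ is uniformly elliptic, and $B$ and $F$ are $C^\gamma$ up to a $C^{1,\gamma}$ interface from each side, then $H^1$ solutions of $\dv(B\nabla v)=\dv F$ are $C^{1,\gamma}$ up to the interface from each side.

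\begin{thm}\label{theoremlwp}\label{lwp}
Let $0<\gamma<1$ and let $\rho_0$ be a regular patch. Then \eqref{sg} has a unique regular solution with datum $\rho_0$ on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\|D^2\psi\|_\gamma$ is unbounded on $[0,T^*)$. Moreover, all patches close to $\rho_0$ in $C^{1,\gamma}$ are regular, with a uniform bound for $\|D^2\psi\|_\gamma$.
\end{thm}

Proof: Fix an open set $D\subset\T^2$ with $C^{1,\gamma}$ boundary, and let $\rho^0$ be $\rho_+$ in $D$ and $\rho_-$ outside. Let $E$ be the Banach space of continuous periodic vector fields which are $C^{1,\gamma}$ up to $\partial D$ from each side. Take a bi-Lipschitz homeomorphism $X\in\mathrm{id}+E$, and choose the constant $c(X)$ so that $c(X)\rho^0\circ X^{-1}$ has mean one. For this density, the equations for $P=\nabla\psi\circ X\in\mathrm{id}+E$ are
\begin{equation}\label{lag}
\begin{gathered}
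\det\nabla P-c(X)\rho^0\det\nabla X=0,\qquad dP_1\wedge dX_1+dP_2\wedge dX_2=0,\\
\int_{\T^2}(P-X)\det\nabla X=0 .
\end{gathered}
\end{equation}
The first two expressions are piecewise $C^\gamma$, always have zero mean, and depend smoothly on $(X,P)$. Let $\mathcal U$ be the set of those $X$ for which the patch is regular.

At $X\in\mathcal U$, write the variation of $P$ as $W\circ X$. The linearization of \eqref{lag} in $P$ is
$$
A:\nabla W=h_1,\qquad \partial_xW_2-\partial_yW_1=h_2,\qquad A=\cof D^2\psi,
$$
with the mean of $W$ prescribed. The matrix $A$ is uniformly positive and divergence free. Pointwise we have
$$
|\nabla W|^2\leq -C_1\det\nabla W+C_2(h_1^2+h_2^2),
$$
and $\det\nabla W$ has zero mean. The method of continuity along the segment from the identity to $A$ then gives a unique solution $W\in H^1$ for all $h_1,h_2\in L^2$ of zero mean. Eliminating $W_2$, we obtain
$$
\partial_x\Big(\frac{A_{11}\partial_xW_1+2A_{12}\partial_yW_1}{A_{22}}\Big)+\partial_y^2W_1=\partial_x\Big(\frac{h_1-A_{12}h_2}{A_{22}}\Big)-\partial_yh_2 .
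$$
If $h_1,h_2$ are piecewise $C^\gamma$, the Schauder estimate shows that $\nabla W_1$ is piecewise $C^\gamma$, and then so is $\nabla W_2$. The linearization is therefore an isomorphism.

By the implicit function theorem and \eqref{stab}, the set $\mathcal U$ is open and $P=\mathcal P(X)$ is smooth on it. This proves the last assertion. The equation for the trajectories,
\begin{equation}\label{ode}
X_t=(\mathcal P(X)-X)^\perp,
\end{equation}
is a smooth ODE in $\mathcal U$. It preserves $\det\nabla X$, so $c(X)=1$ for all time, and it yields a regular solution. Conversely, by Gr\"onwall's lemma the trajectories of any regular solution lie in $\mathcal U$ and solve \eqref{ode}. This gives uniqueness.

Finally, suppose that $\|D^2\psi\|_\gamma$ stays bounded on a finite interval $[0,T^*)$. Then $X_t$ is bounded in $E$, and $X(t)$ converges to a bi-Lipschitz map. The limit is in $\mathcal U$ by the Arzel\`a--Ascoli theorem, so the solution can be continued. \hfill$\square$

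\medskip

From now on we work near a steady strip. Define $d$ by $\rho_+d+\rho_-(2\pi-d)=2\pi$, and consider the patches
\begin{equation}\label{strip}
\Omega^+=\{f(x)<y<d-f(-x)\},\qquad \int_\T f\,dx=0 .
\end{equation}
They are invariant under the rotation by $\pi$ about $(0,d/2)$. By uniqueness and conservation of area, the form \eqref{strip} persists as long as the interfaces are graphs. It is thus enough to follow $\Gamma=\{y=f(x)\}$. For $f=0$ the patch is regular and steady. Its potential $\bar\psi$ has $D^2\bar\psi=\operatorname{diag}(1,\rho_\pm)$.

For small $f$ we take $D=\T\times(0,d)$ and
$$
X_0(s,\sigma)=\big(s,\ \sigma+\chi(\sigma)f(s)-\chi(d-\sigma)f(-s)\big),
$$
where $\chi$ is a fixed cutoff equal to one near $0$. The following lemma will justify our continuity arguments. Its proof is the relabeling argument of Ebin and Marsden \cite{EM}.

\begin{lemma}\label{tang}
Suppose that $X_0\in\mathcal U$, and that $(V\partial_s)^jf\in C^{1,\gamma}$ for $j=1,2$ and for both $V=\sin s$ and $V=1-\cos s$. Then $J,g,n,\mu$ are continuous in $t\in[0,T^*)$ for the norm
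\begin{equation}\label{norm}
\|h\|_{C^\gamma}+\sup_{0<|s|\leq\pi}|s|^{1-\gamma}|h'(s)| .
\end{equation}
At $t=0$ they are also continuous for this norm along the family $\tau f$, as long as its patches are regular.
\end{lemma}

Proof: Let $\eta_\theta$ be the flow of $V(s)\partial_s$, which preserves $D$. Both $\mathcal P$ and the flow map of \eqref{ode} are smooth and commute with $X\mapsto X\circ\eta_\theta$. By hypothesis, $\theta\mapsto X_0\circ\eta_\theta$ is $C^1$ with values in $\mathrm{id}+E$. Differentiating at $\theta=0$, we see that $V\partial_sX$ and $V\partial_sP$ belong to $E$ and depend continuously on $t$, or on $\tau$. Hence $Vh'$ is continuous with values in $C^\gamma$ for each of the four functions $h$. The function $\sin s\,h'(s)$ must vanish at $s=0$, because $h$ is bounded. This controls \eqref{norm} away from $s=\pi$, and the second field does so near $s=\pi$. \hfill$\square$

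\section{Bounds for the Hessian: summing over scales}

In this section time is frozen. For a function $h$ on $\T$ and $0<r\leq\pi$ we define
$$
[h]_r=\sup_{r/4\leq|s|,|s'|\leq r}\Big(\frac{r}{|s-s'|}\Big)^{1/2}|h(s)-h(s')|,\qquad h_o(r)=\frac{h(r)-h(-r)}2 .
$$
The points $s,s'$ may have opposite signs, so $|h_o(r)|\leq[h]_r$. A \emph{weight} is a positive function with $w(r)\leq Cw(r')\max(r/r',r'/r)^{1/2}$. If $\Phi(s)-s$ is periodic, we write
\begin{align*}
\C_\Phi h(s)&=\frac1{2\pi i}PV\!\int_\T h(\sigma)\cot\frac{\Phi(\sigma)-\Phi(s)}2\,\Phi'(\sigma)\,d\sigma,\\
Hh(s)&=\frac1{2\pi}PV\!\int_\T h(\sigma)\cot\frac{s-\sigma}2\,d\sigma .
\end{align*}
Both operators annihilate constants, and $\C_\Phi=iH$ when $\Phi(s)=s$.

The next lemma is the form in which we use the cancellation of \cite{BC,CG}: only the mismatch between the two sides of the origin accumulates from one scale to the next.

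\begin{lemma}\label{sio}
Let $w$ be a weight and $[h]_r\leq w(r)$. Then $[Hh]_r\lesssim w(r)$, and for $0<|s|\leq|s'|\leq1$,
\begin{equation}\label{sum}
Hh(s')-Hh(s)=\frac2\pi\int_{|s|}^{|s'|}h_o(r)\frac{dr}r+O\big(w(|s|)+w(|s'|)\big).
\end{equation}
If in addition $|\Phi'-1|\leq1/2$ and $[\Phi']_r\leq\delta\leq1$ for all $r$, then
\begin{equation}\label{cauchy}
[\C_\Phi h-iHh]_r\lesssim\delta\,w(r).
\end{equation}
\end{lemma}

Proof: Fix $r$ and subtract the constant $h(r)$. Adding the oscillations over dyadic scales gives
$$
|h(\sigma)|\lesssim w(r)\max(|\sigma|/r,\,r/|\sigma|)^{1/2}.
$$
For $r/4\leq|s|\leq r$ we split $Hh(s)=I_1+I_2+I_3$. The term $I_1$ is the part $|\sigma-s|<r/16$, taken with a smooth cutoff, $I_2$ is the rest of $|\sigma|\leq2r$, and $I_3$ is the part $|\sigma|>2r$.

By the Plemelj--Privalov theorem, $|I_1|+[I_1]_r\lesssim w(r)$. In $I_2$ the kernel is $O(1/r)$ and its $s$-derivative is $O(1/r^2)$, so the same bound holds. In $I_3$ the $s$-derivative of the kernel is $O(\sigma^{-2})$, so $I_3$ has Lipschitz constant $O(w(r)/r)$ on the whole interval $[-r,r]$. At $s=0$ the even part of $h$ cancels, and
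$$
I_3(0)=-\frac1\pi\int_{2r}^\pi h_o(\sigma)\cot\frac\sigma2\,d\sigma .
$$
Since $\cot(\sigma/2)=2/\sigma+O(\sigma)$, the first two claims follow.

The kernel of $\C_\Phi-iH$ is
$$
k=\frac1{\pi i}\,\partial_\sigma\log\frac{\sin\frac12(\Phi(\sigma)-\Phi(s))}{\sin\frac12(\sigma-s)}
=\frac1{\pi i}\,\frac{\Phi'(\sigma)-\Delta}{(\sigma-s)\Delta}+k_1,
$$
where $\Delta$ is the average of $\Phi'$ between $s$ and $\sigma$. The term $k_1$ comes from the smooth part of the cotangent, and vanishes when $\Phi'\equiv1$. We know that $\Phi'$ has mean one and that
$$
|\Phi'(\sigma)-\Phi'(r)|\lesssim\delta\big(1+|\log(|\sigma|/r)|\big).
$$
Therefore $k$ obeys the bounds used for $I_2$ and $I_3$, multiplied by $\delta$ and by logarithms of $|\sigma|/r$ or $|s|/r$. These logarithms do not affect the convergence of the integrals. In the region of $I_1$,
$$
|k|+|\sigma-s||\partial_sk|\lesssim\delta r^{-1/2}|\sigma-s|^{-1/2}.
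$$
Also, $k$ is the $\sigma$-derivative of a function with oscillation $O(\delta)$ there. Its integral against the cutoff is thus $O(\delta)$, with Lipschitz constant $O(\delta/r)$ in $s$. Writing $h(\sigma)=(h(\sigma)-h(s))+h(s)$, the usual proof of the Plemelj--Privalov theorem gives the bound $C\delta w(r)$. \hfill$\square$

\medskip

We now consider a regular patch of the form \eqref{strip}. Let $\e$ be small, $0<\gamma\leq\e^3$, $0\leq\lambda\leq2$ and $K\geq1$. Write
$$
\xi=|s|^\gamma,\qquad \nu(r)=\mu(0)+r^\gamma,
$$
where $\nu$ is evaluated at $r=|s|$ in pointwise statements. Our hypotheses on the interface are
\begin{equation}\label{H}
\begin{gathered}
|J-1|\leq\e,\qquad [J]_r\leq\gamma,\qquad [g]_r\leq K\gamma r^\gamma,\qquad |g(s)-g(0)|\leq K\e\xi,\\
\Big|\frac{2\kappa}\pi g_o(r)+\lambda\gamma r^\gamma\Big|\leq K\e\gamma r^\gamma\quad\text{for }r\leq1 .
\end{gathered}
\end{equation}
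We say that the patch has property $B(L)$ if
$$
L^{-1}\nu\leq\mu\leq L\nu,\qquad |n|\leq L\e,\qquad [\mu]_r+\nu(r)[n]_r\leq L\gamma r^\gamma .
$$
Implicit constants below depend only on $\rho_\pm$ and $K$. They do not depend on $\e$, $\gamma$ or $\mu(0)$.

\begin{prop}\label{boot}
There is $L=L(\rho_\pm,K)$ such that, for $\e$ small, \eqref{H} and $B(2L)$ imply $B(L)$. In that case
\begin{equation}\label{mu}
\mu(s)=\mu(0)+\lambda\xi+O(\e\xi),\qquad \mu(0)=1-\lambda+O(\e).
\end{equation}
\end{prop}

Proof: We denote by $C_L$ the constants that may depend on $L$. The functions $g,n,\mu$ differ from their values at $s=1$ by at most $C_L\gamma(1+|\log|s||)$. By \eqref{means},
\begin{equation}\label{one}
|g(1)|+|n(1)|+|\mu(1)-1|\leq C_L\gamma .
\end{equation}
The same reasoning, using only \eqref{H}, gives $\int|g|\,ds\lesssim\gamma$, and hence $|f|\lesssim\gamma$ and $|g|\lesssim\e$.

We first control the solution away from $\Gamma$. By \eqref{stab}, $\|\nabla(\psi-\bar\psi)\|_{L^2}\lesssim\gamma$. In the plane, convex solutions of $\det D^2\psi=\text{const}>0$ have interior bounds for all derivatives in terms of that constant and of $\sup|\nabla\psi|$ (see \cite{FigB}). Near the middle line of each phase, \eqref{diff} is therefore a uniformly elliptic equation with smooth coefficients and zero right-hand side. It follows that $D^2\psi=D^2\bar\psi+O(\gamma)$ there, so $Z_\pm=1+O(\gamma)$ on the middle lines. The images under $\Phi_\pm$ of $\Gamma$ and of the middle line are graphs of small slope, and their distance is bounded below.

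Let $h$ be either $Z_\pm$ or
$$
Y_\pm=\big(Z_\pm-ia_\pm g(0)\big)^{-1}.
$$
The function $Y_\pm$ is holomorphic because $\re Z_\pm>0$. We apply Cauchy's formula to $h$ between $\Gamma$ and the middle line. On $\Gamma$ this gives $h=\pm\C_{\Phi_\pm}h$ plus a function with Lipschitz constant $O(\gamma)$. Here $\Phi_\pm'=J(1+in/a_\pm)$, so $[\Phi_\pm']_r\leq C_L\gamma$. By \eqref{cauchy}, whenever $[h]_r\leq w(r)$,
\begin{equation}\label{holo}
h=\pm iHh+e,\qquad [e]_r\leq C_L\gamma\,w(r)+C\gamma r .
\end{equation}

Next we estimate $\mu$. Write $h_1\equiv h_2$ when $[h_1-h_2]_r\leq C_L\e\gamma r^\gamma+C\gamma r^{1/2}$. By Lemma \ref{sio}, $H$ preserves this relation. From $B(2L)$ and \eqref{Z} we get $[Z_\pm]_r\leq C_L\gamma r^\gamma$, $R_\pm\equiv\mu$ and $nR_\pm\equiv\mu n$. The imaginary parts of \eqref{holo} for $Z_\pm$ then read
$$
ag-\frac{\mu n}a\equiv H\mu,\qquad bg-\frac{\mu n}b\equiv-H\mu .
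$$
Solving this system, we obtain
\begin{equation}\label{lin}
\mu\equiv-\kappa Hg,\qquad \mu n\equiv ab\,g .
\end{equation}
For $\e$ small depending on $L$, this gives $[\mu]_r+[\mu n]_r\lesssim\gamma r^\gamma$.

Note that $\int_0^{|s|}\gamma r^\gamma\,dr/r=\xi$. So \eqref{lin}, \eqref{sum} and the last condition in \eqref{H} yield
$$
|\mu(s)-\mu(0)-\lambda\xi|\leq C_L\e\xi .
$$
Together with \eqref{one}, this is \eqref{mu}, with constants $C_L$. It implies $\nu\lesssim\mu\lesssim\nu\lesssim1$. Indeed, if $\lambda\geq1/2$ this is immediate, and if $\lambda\leq1/2$ then $\mu(0)\geq1/3$. Moreover,
$$
\nu[n]_r\lesssim[\mu n]_r+C_L\e[\mu]_r\lesssim\gamma r^\gamma .
$$

It remains to bound $n$, for which we use $Y_\pm$. Put $u=(g-g(0))/\mu$. Then $|u|\lesssim\e$ and $[u]_r\lesssim\gamma r^\gamma/\nu$. By \eqref{Z},
$$
Y_\pm=\frac1\mu\,\frac{1+in/a_\pm}{1-un+ia_\pm u}
=\frac1\mu\Big(1+i\Big(\frac n{a_\pm}-a_\pm u\Big)+2un-a_\pm^2u^2+Q_\pm\Big),
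$$
where $Q_\pm$ is smooth in $(u,n)$ and vanishes to third order at the origin. The function $w=\gamma r^\gamma/\nu^2$ is a weight, and
$$
[Y_\pm]_r\lesssim w,\qquad [u^2/\mu]_r\lesssim\e w,\qquad [Q_\pm/\mu]_r\leq C_L\e^2w,\qquad \int_{|s|}^1w\,\frac{dr}r\leq\frac1\nu .
$$
We add the imaginary parts of \eqref{holo} for $Y_+$ and $Y_-$. The terms $1/\mu$ and $2un/\mu$ cancel, and we are left with
$$
\frac n{ab\mu}-\frac u\mu=-\kappa H\Big(\frac{u^2}\mu\Big)+e_1,\qquad [e_1]_r\leq C_L\e^2w+C\gamma r .
$$
We compare the values at $s$ and at $1$, using \eqref{sum} and \eqref{one}. For $|s|\leq1$ we get
\begin{equation}\label{n}
\frac n{ab\mu}=\frac u\mu-\frac{u(1)}{\mu(1)}+\frac{2\kappa}\pi\int_{|s|}^1\Big(\frac{u^2}\mu\Big)_o\frac{dr}r+O\Big(\frac{C_L\e^2}\nu\Big).
\end{equation}
The right-hand side is $O(\e/\nu)$, so $|n|\lesssim\e$. For $|s|\geq1$ this bound follows from \eqref{one}.

We have recovered each bound in $B(2L)$ with a constant independent of $L$. We choose $L$ larger than these constants, and then $\e$ small. \hfill$\square$

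\medskip

The error in \eqref{mu} is too large to decide whether $\mu(0)$ reaches zero. We need the second order terms for one particular profile. Let
$$
\la h\ra=\frac2\pi\int_0^1h_o(r)\frac{dr}r,\qquad c_0=3ab\int_0^1(4-4\xi+6\xi\log\xi)^2d\xi .
$$

\begin{prop}\label{second}
Assume \eqref{H} and $B(L)$, with $\lambda=1+O(\e)$. Suppose also that, for some $0\leq t\leq\e^{3/2}$ and all $|s|\leq1$,
\begin{equation}\label{G}
g(s)-g(0)=G(\xi)+O(\e^2\xi),\qquad G(\xi)=-\e(4\xi-3\xi^2)+t\xi .
\end{equation}
Then
\begin{align}
\mu(0)&=1+\kappa\la g\ra+c_0\e^2-3ab\,\e t+O(\e^3|\log\e|),\label{tip}\\
\kappa\la\mu-g^2\ra&=-(\kappa^2+ab)\e+O(\e^{3/2}).\label{rate}
\end{align}
\end{prop}

Proof: By \eqref{mu}, $\mu(0)=O(\e)$ and $\mu=\nu(1+O(\e))$. In the variable $\eta=r^\gamma$, hypothesis \eqref{H} says that
\begin{equation}\label{dxi}
\frac{2\kappa}\pi\,g_o(r)\frac{dr}r=-(1+O(\e))\,d\eta .
\end{equation}

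We begin with $n$. Since $u^2/\mu=(g-g(0))^2/\mu^3$, we have
$$
\Big(\frac{u^2}\mu\Big)_o=\frac{2Gg_o}{\nu^3}+O\Big(\frac{\e^2\gamma r^\gamma}{\nu^2}\Big).
$$
We insert this and \eqref{dxi} in \eqref{n}, and integrate by parts:
\begin{align*}
\frac n{ab\mu}&=\frac{G(\xi)}{(\mu(0)+\xi)^2}-\frac{G(1)}{(\mu(0)+1)^2}-\int_\xi^1\frac{2G(\eta)\,d\eta}{(\mu(0)+\eta)^3}+O\Big(\frac{\e^2}\nu\Big)\\
&=-\int_\xi^1\frac{G'(\eta)\,d\eta}{(\mu(0)+\eta)^2}+O\Big(\frac{\e^2}\nu\Big).
\end{align*}
Define
$$
N(\xi)=-\xi\int_\xi^1\frac{G'(\eta)}{\eta^2}\,d\eta=(4\e-t)(1-\xi)+6\e\xi\log\xi .
$$
Shifting $\eta$ by $\mu(0)=O(\e)$ gives $n=abN(\nu)+O(\e^2)$. Therefore
\begin{equation}\label{N}
n=abN(\xi)+O(\e^2|\log\e|),
\end{equation}
and a direct computation gives
\begin{equation}\label{intN}
\int_0^1N\,d\xi=\frac{\e-t}2,\qquad 3ab\int_0^1N^2d\xi=c_0\e^2-3ab\,\e t+ab\,t^2 .
\end{equation}

For $k=2,3$ we write $\mu n^k=(\mu n)^k/\mu^{k-1}$. Its odd part is $kn^{k-1}(\mu n)_o+O(\e^k\gamma r^\gamma)$. By \eqref{lin}, \eqref{dxi} and \eqref{N},
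\begin{equation}\label{mom}
\kappa\la\mu n^k\ra=-k(ab)^k\int_0^1N^{k-1}d\xi+O(\e^k|\log\e|).
\end{equation}

Now we apply \eqref{holo} to $Z_\pm$, and \eqref{sum} between $0$ and $1$. Since $Z_\pm(1)=1+O(\gamma)$, this gives $1-Z_\pm(0)=\pm i\la Z_\pm\ra+O(\gamma)$. Equivalently,
\begin{equation}\label{key}
R_\pm(0)=1\pm\la\im Z_\pm\ra+O(\gamma),\qquad \im Z_\pm(0)=\mp\la R_\pm\ra+O(\gamma).
\end{equation}
From \eqref{Z} we have the expansions
\begin{align*}
aR_++bR_-&=(a+b)\,\mu\Big(1-\frac{n^2}{ab}+O(n^4)\Big),\\
a\im Z_+-b\im Z_-&=(a^2-b^2)\Big(g-\frac{\mu n^3}{(ab)^2}+\mu\,O(n^5)\Big).
\end{align*}
The remainders are smooth in $n$, so they contribute $O(\e^3)$ to $\la\cdot\ra$. Recalling that $\mu(0)=O(\e)$ and $\gamma\leq\e^3$, the two identities in \eqref{key} yield
$$
\mu(0)=1+\kappa\la g\ra-\frac{\kappa\la\mu n^3\ra}{(ab)^2}+O(\e^3),\qquad
\la\mu\ra=-\kappa g(0)+\frac{\la\mu n^2\ra}{ab}+O(\e^3).
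$$
The first of these, with \eqref{mom} and \eqref{intN}, is \eqref{tip}.

For the second, \eqref{one} and \eqref{G} give $g(0)=\e+O(\e^{3/2})$. Hence
$$
\kappa\la\mu\ra=-\kappa^2\e-ab\,\e+O(\e^{3/2}).
$$
Finally, $g=\e(1-4\xi+3\xi^2)+O(\e^{3/2})$, so \eqref{dxi} gives
$$
\kappa\la g^2\ra=-2\e\int_0^1(1-4\xi+3\xi^2)\,d\xi+O(\e^{3/2})=O(\e^{3/2}).
$$
This proves \eqref{rate}. \hfill$\square$

\section{Blow-up of the velocity gradient}

\begin{thm}\label{main}
Let $0<\rho_-<1<\rho_+$. There is $\e_0>0$ with the following property. For all $0<\e<\e_0$ and $0<\gamma\leq\e^3$ there is a regular patch of the form \eqref{strip}, with $f\in C^{1,\gamma}$ smooth away from $x=0$, whose regular solution satisfies
$$
T^*=\tfrac12\e^{3/2}+O(\e^2|\log\e|),\qquad \lim_{t\to T^*}\|\nabla U(t)\|_{L^\infty}=\infty .
$$
On $[0,T^*)$ the interfaces remain graphs, with $|f|\lesssim\gamma$, $|f_x|\lesssim\e$ and $f$ bounded in $C^{1,\gamma}$.
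\end{thm}

Proof: We begin with an observation.

\smallskip
\noindent $(\ast)$ \emph{For fixed $\e$ and $\gamma$, the conditions \eqref{H}, $B(L)$ and $\mu(0)\geq c>0$ imply a bound for $\|D^2\psi\|_\gamma$.}
\smallskip

Indeed, $g,n,\mu$ are then bounded in $C^\gamma$ as functions of $x$. By \eqref{Z} and the symmetry, $Z_\pm$ is bounded in $C^\gamma$ on both interfaces, and $\re Z_\pm$ is bounded below there. A holomorphic function with $C^\gamma$ boundary values on a $C^{1,\gamma}$ domain is $C^\gamma$ in the closure. By the maximum principle and \eqref{Zbulk}, $\psi_{xy}$ and $\psi_{yy}^{\pm1}$ are bounded, so $\Phi_\pm$ is bi-Lipschitz. The claim now follows from \eqref{Zbulk}.

We next define the datum. Let
$$
T=\e^{3/2},\qquad \lambda_0=1+c_0\e^2-\tfrac12(a+b)^2\e T,
$$
and for $|s|\leq1$ put
\begin{equation}\label{data}
g_0(s)=-\frac{\pi\lambda_0\gamma}{2\kappa}\,|s|^\gamma\operatorname{sgn}s+\e\big(1-4|s|^\gamma+3|s|^{2\gamma}\big).
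\end{equation}
The integral of this function is $O(\gamma)$, and so are its values and derivatives at $s=\pm1$. We can therefore extend it smoothly to $\T$, with zero mean and with $C^1$ norm $O(\gamma)$ on $1\leq|s|\leq\pi$. Let $f_0$ be its primitive of zero mean. Then Lemma \ref{tang} applies to $f_0$, and $\kappa\la g_0\ra=-\lambda_0$. For $0\leq\tau\leq1$, the interface $\tau f_0$ satisfies \eqref{H} with $J=1$, $\lambda=\tau\lambda_0$ and a constant depending only on $\rho_\pm$. We fix $K$ as twice this constant, and $L$ as in Proposition \ref{boot}.

We claim that the patch of $f_0$ is regular and satisfies $B(L)$. Consider the set of $\tau_1\in[0,1]$ such that this holds for $\tau f_0$ for all $\tau\leq\tau_1$. It contains $0$. It is open by Theorem \ref{lwp}, Lemma \ref{tang} and Proposition \ref{boot}, since the norm \eqref{norm} controls $\sup_r r^{-\gamma}[h]_r$. To see that it is closed, by $(\ast)$ and the Arzel\`a--Ascoli theorem we only need a lower bound for $\mu(0)$. If $1-\tau\geq C_1\e$ with $C_1$ large, then \eqref{mu} gives $\mu(0)\geq\e$. Otherwise Proposition \ref{second} applies with $t=0$, and
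$$
\mu(0)=1-\tau\lambda_0+c_0\e^2+O(\e^3|\log\e|)\geq\tfrac14(a+b)^2\e T .
$$
This proves the claim.

Now let the patch evolve, and take $t<\min(T,T^*)$. As long as \eqref{H} holds with $\lambda=\lambda_0$, property $B(L)$ persists by Lemma \ref{tang} and Proposition \ref{boot}. In that case \eqref{evol} gives
\begin{gather*}
|\log J|\lesssim\e T,\qquad [\log J]_r\lesssim T\gamma,\qquad [g-g_0]_r\lesssim T\gamma r^\gamma,\\
\partial_t\big(g(s,t)-g(0,t)\big)=\xi+O(\e\xi).
\end{gather*}
Since $T\ll\e$, these estimates strictly improve \eqref{H}. Hence \eqref{H} and $B(L)$ hold for all $t<\min(T,T^*)$. This gives the stated bounds for $f$. The last identity also shows that \eqref{G} holds, with $t$ equal to the time.

Proposition \ref{second} therefore applies at every such time. By \eqref{evol} we have $\frac d{dt}\la g\ra=\la\mu-g^2\ra$, and \eqref{rate} gives
$$
\kappa\la g\ra=-\lambda_0-(\kappa^2+ab)\e t+O(\e^3).
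$$
We substitute this in \eqref{tip} and use $\kappa^2+4ab=(a+b)^2$ to obtain
\begin{equation}\label{final}
\mu(0,t)=(a+b)^2\,\e\Big(\frac T2-t\Big)+O(\e^3|\log\e|).
\end{equation}
A regular solution has $\mu>0$, while $\e T=\e^{5/2}$ is much larger than the error term. We conclude that $T^*<T$.

It remains to prove that $\mu(0,t)\to0$ as $t\to T^*$. The function $f(\cdot,t)$ is bounded in $C^{1,\gamma}$ and $f_t$ is bounded, so $f(\cdot,t)$ converges in $C^{1,\gamma/2}$. Suppose that $\mu(0,t_k)\geq c>0$ along a sequence $t_k\to T^*$. By $(\ast)$, the limit patch is regular. The last assertion of Theorem \ref{lwp}, with exponent $\gamma/2$, then bounds $D^2\psi$ for all $t$ near $T^*$. So $\mu(0,t)$ is bounded below on $[0,T^*)$. By $(\ast)$ again, $\|D^2\psi\|_\gamma$ is bounded on $[0,T^*)$, which contradicts Theorem \ref{lwp}.

Thus $\mu(0,t)\to0$, and \eqref{final} gives the value of $T^*$. By \eqref{psiyy}, both traces of $\psi_{yy}$ at the particle $s=0$ tend to infinity. Since $\partial_yU_1=1-\psi_{yy}$, the theorem follows. \hfill$\square$

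\end{document}
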